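\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cG}{\mathcal G}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb R)}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Arnold Diffusion along the Center Manifolds of $L_1$ and $L_2$\\ in the Spatial Restricted Three Body Problem}
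\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Arnold diffusion along the center manifolds of $L_1$ and $L_2$ in the spatial circular Restricted Three Body Problem. The result holds for every sufficiently small mass ratio $\mu$, and for every energy whose excess over the critical value lies between a large multiple of $\mu^{4/3}$ and a small multiple of $\mu^{2/3}$. On such an energy level the center manifold is a three-sphere. We show that a single orbit accumulates on all of it, except possibly for a small neighbourhood of the vertical Lyapunov orbit, and that the order of the visits can be prescribed. The proof combines topological arguments, a normal form and a study of scattering in Hill's problem. It needs no computer assistance.
\end{abstract}

\noindent\textbf{Key words.} Arnold diffusion, center manifolds, restricted three-body problem, Hill's problem, scattering map.

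\smallskip
\noindent\textbf{AMS subject classifications.} 37J40, 37D10, 37N05, 70F07, 70F15, 70K44.

\section{Introduction}

The center manifold of a collinear equilibrium of the spatial circular Restricted Three Body Problem (RTBP) carries two oscillations, one in the plane of the primaries and one perpendicular to it. On the manifold itself, invariant tori prevent them from exchanging much energy. In this paper we prove that orbits which repeatedly leave the manifold and return to it can move almost all of the energy from one oscillation to the other, in any prescribed pattern. This is instability of the kind discovered by Arnold \cite{Arnold}. What is new is that it is established for the Newtonian equations themselves, for all small mass ratios, with no hypothesis left to be checked numerically.

By comparison, general diffusion theorems need transverse homoclinic orbits and a non-degenerate scattering map. Near a collinear point neither can be computed by perturbing an integrable system, because the limit $\mu\to0$ is Hill's problem. These conditions have therefore been checked on a computer, for particular masses. In the spatial problem the checks have not been rigorous. As far as we know, ours is the first proof of diffusion along these center manifolds in the spatial problem, for any value of $\mu$.

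We first define the property that we prove. We then discuss related work and describe the plan of the paper.

\begin{definition}\label{def:itin}
Let $\Phi_t$ be a local flow on a manifold $M$ and let $S\subset M$. We say that \emph{all itineraries in $S$ are realized} if, for every sequence $U_1,U_2,\dots$ of open subsets of $M$ which meet $S$, there are a point $p\in M$ and times $0\le t_1<t_2<\cdots\to\infty$ with $\Phi_{t_k}(p)\in U_k$ for all $k$.
\end{definition}

Our starting point is the paper of Capi\'nski and Rold\'an \cite{CR}. They enclosed the center manifold of $L_1$ in the planar Sun--Earth problem, and proposed to go on to its scattering map \cite{DLS} and to diffusion. For the planar elliptic problem this programme was carried out numerically in \cite{CGL}, and by computer-assisted proofs for particular masses in \cite{CG,CW}. See \cite{CG2} for the full planar problem, and \cite{DKRS} for an analytic result on diffusion near parabolic infinity.

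For the spatial circular problem the closest work is that of Delshams, Gidea and Rold\'an \cite{DGR,DGR2}, continued with Anderson in \cite{ADGR}. They proved shadowing theorems and gave detailed numerical evidence for drift of the vertical amplitude near the Sun--Earth point $L_1$. Their homoclinic orbits go around the small primary. Ours go around the large one.

Llibre, Mart\'inez and Sim\'o \cite{LMS} studied planar homoclinic orbits which go once around the large primary, by matching Hill's problem with Keplerian motion. The scale $\mu^{4/3}$ already appears in their work, which uses constants obtained by numerical integration of Hill's problem. We use the same decomposition, but let the orbit go around several times and meet the small primary in between. The description of such encounters by their asymptotic data is due to H\'enon and Petit \cite{HP}, and encounter maps are familiar in planetary dynamics \cite{DQT}. Our use of a rapidly rotating phase is a form of the anti-integrable limit \cite{AA}, which was applied to near-collision orbits of the spatial RTBP in \cite{BM}. The role of a linear scattering matrix near a homoclinic loop of a saddle-center-center is known from \cite{KLDG} and the works cited there.

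Our shadowing argument uses Poincar\'e recurrence as in \cite{GLS,GT}. The idea of turning approximate controllability into exact transitivity by a robust expansion mechanism comes from the theory of blenders \cite{BD,NP}. Symplectic blenders have been constructed in the three body problem, in connection with oscillatory motions, in \cite{GP}. They are combined with control theory in \cite{Par}, where the homoclinic dynamics near $L_1$ is listed among the open problems.

The main new step is Proposition \ref{prop:chain}. It says that some finite sequence of encounters changes the amplitude of small vertical oscillations. If this were false, an analytic identity would hold for encounters passing close to the equilibrium, which we cannot compute. We continue the identity along a family of symmetric orbits to distant encounters, which we can compute, and there it fails.

Section \ref{sec:setup} contains the setup and the main result, Theorem \ref{th:main}. In Section \ref{sec:maps} we prove a transitivity theorem for families of maps of a disc. In Section \ref{sec:flows} we show how transitivity of this kind produces orbits of a flow. In Section \ref{sec:rtbp} we verify the hypotheses of both results in the RTBP and prove Theorem \ref{th:main}. Section \ref{sec:closing} lists some open questions, and the Appendix determines the signs of two elementary integrals.

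\section{Setup}\label{sec:setup}

\subsection{The problem and its center manifolds}

We use rotating coordinates in which the Sun, of mass $1-\mu$, is at the origin and the planet, of mass $\mu$, is at $Q_*=(1,0,0)$. The Hamiltonian of the spatial circular RTBP is
\begin{equation}\label{eq:H}
H(Q,P)=\frac12|P|^2+Q_2P_1-Q_1P_2-\frac{1-\mu}{|Q|}-\frac{\mu}{|Q-Q_*|}+\mu Q_1,\qquad Q,P\in\R^3 .
\end{equation}
Let $L$ be one of the two collinear equilibria next to the planet: $L_1$, between the primaries, or $L_2$, beyond the planet. It is of type saddle $\times$ center $\times$ center.

When $\mu$ and $\mu^{-2/3}(h-H(L))>0$ are small, the center manifold of $L$ meets the level $\{H=h\}$ in an invariant three-sphere $\Lambda_h$ (see Section \ref{sec:nf}). This sphere consists of all orbits of energy $h$ which stay near $L$ forever, so it does not depend on the choice of center manifold. The share of the energy held by the vertical oscillation is measured by
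\[
\mathcal V=\frac{P_3^2+4Q_3^2}{2\,(h-H(L))}.
\]
On $\Lambda_h$ it ranges from $0$, on the planar Lyapunov orbit, to approximately $1$, on the vertical Lyapunov orbit. We set
\[
\Lambda_h^\varepsilon=\Lambda_h\cap\{\mathcal V\le1-\varepsilon\}.
\]
This set occupies approximately the fraction $1-\varepsilon$ of the invariant volume of $\Lambda_h$.

\subsection{Statement of the main result}

\begin{theorem}[Main Theorem]\label{th:main}
Let $L=L_1$ or $L=L_2$. For every $\varepsilon\in(0,1)$ there is $c>0$ with the following property. If $\mu>0$ and
\begin{equation}\label{eq:range}
c^{-1}\mu^{4/3}\le h-H(L)\le c\,\mu^{2/3},
\end{equation}
then all itineraries in $\Lambda_h^\varepsilon$ are realized by the flow of \eqref{eq:H} on the level $\{H=h\}$.

The realizing orbits can be chosen to stay, for all $t\ge0$, at distance at least $\mu^{1/3}/3$ from the planet and at most $C\mu^{1/3}$ from the circle $\{|Q|=1,\ Q_3=0\}$. Here $C$ is an absolute constant.
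\end{theorem}

The range \eqref{eq:range} is non-empty for every $\mu\le c^3$. Taking for $U_k$ the members of a countable base which meet $\Lambda_h^\varepsilon$, each repeated infinitely often, we obtain the following.

\begin{corollary}
Under \eqref{eq:range} there is a bounded orbit whose $\omega$-limit set contains $\Lambda_h^\varepsilon$. In particular, there are orbits which start arbitrarily close to the planar Lyapunov orbit and later come arbitrarily close to $\Lambda_h\cap\{\mathcal V=1-\varepsilon\}$. Every continuous first integral on $\{H=h\}$ is constant on $\Lambda_h^\varepsilon$.
\end{corollary}

\begin{remark}
The sets $U_k$ are chosen after $\mu$ and $h$, and may be arbitrarily small. Thus the orbits accumulate on every KAM torus in $\Lambda_h^\varepsilon$, and also on every point in the resonant gaps between the tori.
\end{remark}

\begin{remark}
No such drift takes place inside $\Lambda_h$. The return map \eqref{eq:return} below satisfies the hypotheses of Moser's small twist theorem \cite{Moser62}. Hence the oscillation of $\mathcal V$ along orbits in $\Lambda_h$ tends to zero with $c$.
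\end{remark}

\begin{remark}
The constant $c$ is not explicit. The theorem therefore does not cover a mass ratio given in advance, such as that of the Sun and the Earth.
\end{remark}

\section{Topological approach to transitivity for maps}\label{sec:maps}

In Section \ref{sec:rtbp} we shall approximate the inner and the homoclinic dynamics by three kinds of maps: rotations, twists and one hyperbolic linear map. Here we show that any good enough approximation of these maps is transitive at all scales.

Let $\D_r=\{u\in\C:|u|<r\}$ and $\D=\D_1$, and identify $\C$ with $\R^2$. A \emph{local map} is a $C^1$ diffeomorphism between open subsets of $\D$. Local maps are composed wherever the composition is defined. Fix $\kappa>1$. The \emph{model maps} are
\begin{equation}\label{eq:model}
R_\phi(u)=e^{i\phi}u,\qquad S_t(u)=e^{it|u|^2}u,\qquad \Delta=\diag(\kappa,\kappa^{-1}),
\end{equation}
where $\phi,t\in\R$ and $\Delta$ has domain $\D\cap\Delta^{-1}\D$.

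\begin{definition}
Let $\cG_n$, $n\ge1$, be sets of local maps, each closed under composition. A local map $g$ with $g(0)=0$ is \emph{approximated by $(\cG_n)$} if, on each compact subset of its domain, it is the $C^1$ limit as $n\to\infty$ of maps $g_n\in\cG_n$ with $g_n(0)=0$.
\end{definition}

Let $\cG$ be the set of all compositions of model maps. It is closed under inversion, because $\Delta^{-1}=R_{\pi/2}\Delta R_{-\pi/2}$.

\begin{lemma}\label{lem:jets}
For all $u,u'\in\D\setminus\{0\}$ and $A\in\SL$ there is $g\in\cG$ with $g(u)=u'$ and $Dg(u)=A$.
\end{lemma}

\begin{proof}
Let $J_0$ denote multiplication by $i$. We have $|\Delta R_\phi u|<1$ for all $\phi$ in some interval. For these $\phi$ and small $s$, the element
\[
R_{-\phi}\Delta^{-1}R_s\Delta R_\phi=\exp(sJ_\phi'),\qquad J_\phi'=R_{-\phi}\Delta^{-1}J_0\Delta R_\phi,
\]
of $\cG$ is defined near $u$. The matrix $\Delta^{-1}J_0\Delta$ is the sum of a positive multiple of $J_0$ and a non-zero symmetric traceless matrix. So $J'_\phi$ moves along a circle in an affine plane of $\mathfrak{sl}(2,\R)$ which misses the origin, and three of these matrices form a basis. Consequently every element of $\SL$ close to the identity coincides near $u$ with an element of $\cG$. The orbits of $\cG$ in $\D\setminus\{0\}$ are therefore open, and by connectedness there is only one.

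The derivatives at $u$ of the elements of $\cG$ which fix $u$ form a subgroup of $\SL$. It contains the small shears which fix the vector $u$, and hence all of them. It also contains the derivatives of $R_{-t|u|^2}S_t$, which are the shears $v\mapsto v+2t\langle u,v\rangle iu$. These two groups of shears generate $\SL$.
\end{proof}

\begin{theorem}\label{th:maps}
Suppose that all model maps are approximated by $(\cG_n)$, and let $r<1$. Then the following holds for all large $n$. For any non-empty open sets $U,V\subset\D_r$ there is $g\in\cG_n$ which maps a point of $U$ into $V$.
\end{theorem}

\begin{proof}
Every element of $\cG$ is approximated by $(\cG_n)$. Since $\cG$ is closed under inversion, the same is true for the sets $\cG_n^{-1}$ of inverse maps. We shall use only finitely many elements of $\cG$, chosen independently of $n$, $U$ and $V$. We may assume $r>1/2$. Put $r_0=1/(4\kappa)$ and $\mathcal R=\{r_0<|u|<r\}$.

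\emph{Step 1. Leaving the origin.} Fix $\kappa'\in(1,\kappa)$ and finitely many angles $\phi_j$ such that $\max_j|\Delta R_{\phi_j}u|>\kappa'|u|$ for all $u\ne0$. The approximations of the maps $\Delta R_{\phi_j}$ fix the origin and converge in $C^1$. So for large $n$ and each $u$ with $0<|u|\le r_0$, one of them satisfies $\kappa'|u|\le|g(u)|\le2\kappa|u|\le 1/2$. Iterating, we can move any such $u$ into $\mathcal R$. The same applies to $\cG_n^{-1}$. We may thus assume $U,V\subset\mathcal R$.

\emph{Step 2. Stretching.} A \emph{horizontal arc} of width $d$ is the graph, over an interval of length $d$ of the first axis, of a $C^1$ function with slope at most $1/2$ in absolute value. Vertical arcs and their heights are defined by exchanging the axes. A map whose derivative is close to $\diag(3,1/3)$ sends horizontal arcs to horizontal arcs, and at least doubles their width.

Fix $u_0\in\mathcal R$. For each $u\in\overline{\mathcal R}$, Lemma \ref{lem:jets} gives $g\in\cG$ with $g(u)=u_0$ and $Dg(u)=\diag(3,1/3)$. On a small disc around $u$, all maps $C^1$ close to $g$ take values in $\mathcal R$ and double widths. Cover $\overline{\mathcal R}$ by finitely many of these discs. There is $d_0>0$ such that each horizontal arc in $\mathcal R$ of width less than $d_0$ lies in one of them.

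Now start from a horizontal segment in $U$, however short, and apply the approximating maps repeatedly. We obtain a horizontal arc $\Gamma\subset\mathcal R$ of width $d_0$, contained in $U$ or in the image of $U$ under an element of $\cG_n$. In the same way $\cG_n^{-1}$ produces from $V$ a vertical arc $\Gamma'\subset\mathcal R$ of height $d_0$. Let $u_1$ and $u_2$ be the points of $\Gamma$ and $\Gamma'$ over the midpoints of their intervals.

\emph{Step 3. Crossing.} For $(u,u')\in\overline{\mathcal R}\times\overline{\mathcal R}$ choose $g\in\cG$ with $g(u)=u'$ and $Dg(u)=\diag(3,1/3)$. Choose $d\in(0,d_0/2)$ so that maps $C^1$ close to $g$ double widths on the disc of radius $3d$ around $u$. Suppose that $(u_1,u_2)$ is close to $(u,u')$ and that $\tilde g$ is $C^1$ close to $g$. Then $|\tilde g(u_1)-u_2|<d/4$, and $\tilde g(\Gamma)$ contains a horizontal arc which extends a horizontal distance $d$ to both sides of $\tilde g(u_1)$. By the intermediate value theorem this arc meets $\Gamma'$. Finitely many of the neighbourhoods of pairs $(u,u')$ cover $\overline{\mathcal R}\times\overline{\mathcal R}$, and the theorem follows.
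\end{proof}

\section{From maps to flows}\label{sec:flows}

We now prove the shadowing result that we need. It is a variant of those in \cite{GLS,GT}.

Let $\Phi_t$ be a sufficiently smooth local flow on a six-dimensional manifold, with a first integral $K$. Assume that there is a chart with coordinates $(a,b,\xi)$, where $|a|,|b|\le2\delta$ and $\xi$ lies in an open ball of $\R^4$, in which
\begin{equation}\label{eq:fenichel}
\dot a=\lambda_u(a,b,\xi)\,a,\qquad \dot b=-\lambda_s(a,b,\xi)\,b,\qquad \dot\xi=X(\xi)+ab\,Y(a,b,\xi).
\end{equation}
Assume that $Y$ is bounded and that
\begin{equation}\label{eq:rates}
\lambda_u,\lambda_s\ge2,\qquad \langle DX(\xi)v,v\rangle\le|v|^2\quad\text{for all }v .
\end{equation}
Let $M$ be a level set of $K$. We assume that $\Lambda=M\cap\{a=b=0\}$ is a compact regular level of $K(0,0,\cdot)$, on which $X$ preserves a smooth volume. Near $\Lambda$ we have $K(a,0,\xi)=K(0,b,\xi)=K(0,0,\xi)$. Write
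\[
\mathbf u(\xi)=(\delta,0,\xi),\qquad \mathbf s(\xi)=(0,\delta,\xi).
\]

\begin{definition}
There is a \emph{transverse connection} from $\xi\in\Lambda$ to $\xi'\in\Lambda$ if $\Phi_T(\mathbf u(\xi))=\mathbf s(\xi')$ for some $T>0$, and $\partial_a(a\circ\Phi_T)\ne0$ at $\mathbf u(\xi)$. We write $\xi\preceq\xi'$ if one can pass from $\xi$ to $\xi'$ by finitely many transverse connections and orbit segments in $\Lambda$. The segments may be followed in either time direction.
\end{definition}

For a forward invariant open set $O\subset M$ let
\[
\mathcal A(O)=\{\xi\in\Lambda:\ (0,b,\xi)\in O\text{ for some }|b|<2\delta\}.
\]
This set is open in $\Lambda$ and forward invariant.

\begin{lemma}\label{lem:shadow}
If $\xi\in\overline{\mathcal A(O)}$ and $\xi\preceq\xi'$, then $\xi'\in\overline{\mathcal A(O)}$.
\end{lemma}

\begin{proof}
By Poincar\'e recurrence, forward recurrent points are dense in $\mathcal A(O)$. The whole orbit of such a point lies in the closure of its forward orbit. Hence $\overline{\mathcal A(O)}$ is invariant in both time directions. It remains to treat one transverse connection from $\xi$ to $\xi'$.

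Take a forward recurrent $\xi_0\in\mathcal A(O)$ close to $\xi$, and a point $q=(0,b_0,\xi_0)\in O$. Since $\partial_\xi K(q)\ne0$, there is a smooth arc $\Gamma\subset O$ through $q$, parameterized by $a$. For large $t$ let $\Gamma_t$ be the maximal subarc containing $q$ whose points satisfy $|a|\le2\delta$ during the time $[0,t]$. Along their orbits $|a(s)|\le2\delta e^{-2(t-s)}$ and $|b(s)|\le2\delta e^{-2s}$. Thus $\Gamma_t$ has diameter $O(e^{-2t})$, and $ab=O(e^{-2t})$ throughout. By \eqref{eq:rates} and Gronwall's inequality, the $\xi$-coordinate stays within $O(e^{-t})$ of $\Phi_s(\xi_0)$ for $s\in[0,t]$.

So $\Phi_t(\Gamma_t)$ is an arc in $O$ which runs from $a=-2\delta$ to $a=2\delta$. By the choice of $\xi_0$ and of a large return time $t$, we can make its last two coordinates uniformly as close to $(0,\xi)$ as we wish. The function $a\circ\Phi_T$ changes sign at $\mathbf u(\xi)$ along the line $\{(a,0,\xi)\}$. It therefore vanishes at points of these arcs arbitrarily close to $\mathbf u(\xi)$. Their images under $\Phi_T$ lie in $O\cap\{a=0\}$ and are arbitrarily close to $\mathbf s(\xi')$.
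\end{proof}

\begin{theorem}\label{th:flows}
Let $\mathcal U$ be an open subset of $\Lambda$. Suppose that for any non-empty open sets $U,V\subset\mathcal U$ there are $\xi\in U$ and $\xi'\in V$ with $\xi\preceq\xi'$. Then all itineraries in $\mathcal U$ are realized by the flow on $M$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:shadow}, if $\mathcal A(O)$ meets $\mathcal U$, then it is dense in $\mathcal U$. Let $U_k\subset M$ be open sets which meet $\mathcal U$. We construct relatively compact open sets $N_k\subset M$ and times $t_k$ such that
\[
\overline{N_{k+1}}\subset N_k,\qquad t_{k+1}\ge t_k+1,\qquad \Phi_{t_k}(N_k)\subset U_k,\qquad \mathcal A(O_k)\cap\mathcal U\ne\emptyset,
\]
where $O_k$ is the union of the forward orbits of the points of $N_k$.

Let $t_1=0$ and let $N_1$ be a small neighbourhood of a point of $U_1\cap\mathcal U$. Given $N_k$, the open set $\mathcal A(O_k)\cap\mathcal U\cap U_{k+1}$ is non-empty, so it contains a forward recurrent point $\xi$. The forward orbit of some $q\in N_k$ passes through a point $(0,b,\xi)$. It therefore visits $U_{k+1}$ at arbitrarily large times. Let $t_{k+1}\ge t_k+1$ be one of them, and let $N_{k+1}$ be a small neighbourhood of $q$. Any point of $\bigcap_k\overline{N_k}$ realizes the itinerary.
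\end{proof}

\section{Diffusion around $L_1$ and $L_2$ in the Restricted Three Body Problem}\label{sec:rtbp}

Section \ref{sec:coord} introduces coordinates which are valid along the whole orbit of the planet. In Section \ref{sec:nf} we obtain the rotations and twists in \eqref{eq:model} from the flow on $\Lambda_h$. In Sections \ref{sec:passage}--\ref{sec:scattering} we obtain $\Delta$ from homoclinic orbits. Section \ref{sec:proof} completes the proof.

\subsection{Scaled Poincar\'e coordinates}\label{sec:coord}

We use the osculating elements of the Kepler problem $\frac12|P|^2-|Q|^{-1}$. Let $\mathsf a$ be the semimajor axis and $\ell$ the mean longitude. Let $\varpi_1$ and $\varpi_2$ be the longitudes of the pericenter and of the node, and put $G=|Q\times P|$, $G_3=(Q\times P)_3$. Define $m$ by
\[
\mu=3|m|^3,\qquad m<0\text{ if }L=L_1,\qquad m>0\text{ if }L=L_2 .
\]
Define $w,\eta\in\R$ and $\zeta=(\zeta_1,\zeta_2)\in\C^2$ by
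\[
\sqrt{\mathsf a}=1+mw,\qquad \ell=m\eta,\qquad m\zeta_1=-\sqrt{2(\sqrt{\mathsf a}-G)}\,e^{i\varpi_1},\qquad m\zeta_2=i\sqrt{2(G-G_3)}\,e^{i\varpi_2}.
\]
Up to scaling and constant rotations, these are Poincar\'e's variables, which are canonical and real analytic near the circular planar orbit of radius one. The conjugate pairs are $(\eta,w)$ and $(\Re\zeta_j,\Im\zeta_j)$, and $\eta$ is defined modulo $2\pi/|m|$. The new Hamiltonian $K_m=m^{-2}(H+\frac32-2\mu)$ is
\begin{equation}\label{eq:Km}
K_m=E_m(w)+\frac12|\zeta|^2+V_m,\qquad V_m=3|m|\Big(\frac1{|Q|}+Q_1-2-\frac1{|Q-Q_*|}\Big),
\end{equation}
where $E_m(w)=m^{-2}\big(\frac12-mw-\frac12(1+mw)^{-2}\big)=-\frac32w^2+O(m)$.

The vector $(Q-Q_*)/m$ is analytic in $(m,w,\eta,\zeta)$. At $m=0$ it equals
\begin{equation}\label{eq:xyz}
(x,y,z)=(2w+\Re\zeta_1,\ \eta+2\Im\zeta_1,\ \Re\zeta_2).
\end{equation}
Put $r=|(x,y,z)|$. For either sign of $m$, the function $K_m$ extends analytically to $m=0$ on $\{r\ne0\}$, with
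\begin{equation}\label{eq:K0}
K_0=-\frac32w^2+\frac12|\zeta|^2-\frac\gamma r,\qquad\gamma=3 .
\end{equation}
This is Hill's problem. Other values of $\gamma$ will arise from it by scaling. Its equations are
\begin{equation}\label{eq:hill}
\dot w=-\frac{\gamma y}{r^3},\qquad \dot\eta=-3w+\frac{2\gamma x}{r^3},\qquad \dot\zeta_1=-i\zeta_1+\gamma\frac{2y-ix}{r^3},\qquad \dot\zeta_2=-i\zeta_2-\frac{i\gamma z}{r^3}.
\end{equation}
It follows that $(\dot x,\dot y,\dot z)=(\Im\zeta_1,\,w-2x,\,\Im\zeta_2)$ and
\[
K_0=\tfrac12(\dot x^2+\dot y^2+\dot z^2)-\tfrac32x^2+\tfrac12z^2-\gamma/r .
\]
For $\gamma=3$ there is an equilibrium $L_H$ at $(x,y,z)=(1,0,0)$, with $w=2$, $\eta=0$ and $K_0=-9/2$. Its continuation in $m$ is $L$.

Two symmetries will be used. The \emph{reflection} $\zeta_2\mapsto-\zeta_2$ commutes with the flow. We call its fixed points \emph{planar}, and at such points we call the $\zeta_2$-direction \emph{vertical}. The \emph{reversor} $(w,\eta,\zeta)\mapsto(w,-\eta,\bar\zeta)$ reverses time.

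Finally, for each $C_0$ there is $C$ such that for all small $m$, including $m=0$,
\begin{equation}\label{eq:decay}
|D^jV_m|\le C|\eta|^{-1-j}\quad(j=1,2)\qquad\text{if}\quad|w|+|\zeta|\le C_0,\quad C\le|\eta|\le4/|m| .
\end{equation}
For $m=0$ this is clear, with $V_0=-3/r$. For $m\ne0$, the distance $|Q-Q_*|$ is at least a constant times $|m\eta|$ in this region. So the derivatives of order $j$ of the bracket in \eqref{eq:Km}, taken in the unscaled variables, are $O(|m\eta|^{-1-j})$. Each derivative in the scaled variables brings a factor $m$.

\subsection{Normal form and the dynamics on the center manifold}\label{sec:nf}

With $\tilde x=x-1$, the linearization of Hill's problem at $L_H$, subject to a force $F$, is
\begin{equation}\label{eq:linear}
\ddot{\tilde x}-2\dot y-9\tilde x=F_1,\qquad \ddot y+2\dot{\tilde x}+3y=F_2,\qquad \ddot z+4z=F_3 .
\end{equation}
The eigenvalues are $\pm\lambda$, $\pm i\omega$ and $\pm2i$, where $\lambda^2=2\sqrt7+1$ and $\omega^2=2\sqrt7-1$. Note that $\lambda>2$ and that $\omega$ is irrational.

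We use the center manifold theorem in the following standard form \cite[Chapter 5]{SSTC}. Straightening the center-stable and center-unstable manifolds and their strong fibers brings the system near $L$ to the form \eqref{eq:fenichel}. For any fixed $k$ this can be done by a change of coordinates which is $C^k$, jointly with $m$, on a neighbourhood independent of $m$. We take $k$ large and make the construction symmetric under the reflection. On the center manifold we use canonical coordinates $\xi=(\xi_1,\xi_2)\in\C^2$ in which the reflection is $\xi_2\mapsto-\xi_2$ and the Hamiltonian is in Birkhoff normal form:
\begin{equation}\label{eq:bnf}
K_m=K_m(L)+\omega_mI_1+\nu_mI_2+K^{(4)}_m(I_1,I_2)+O(|\xi|^5),\qquad I_j=\tfrac12|\xi_j|^2 .
\end{equation}
Here $\omega_0=\omega$, $\nu_0=2$, and $K_m^{(4)}$ is a quadratic form. The linear part of $X$ is skew-symmetric, so \eqref{eq:rates} holds on a small neighbourhood.

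The hyperbolic eigenvectors satisfy $(\lambda^2+3)y=\mp2\lambda\tilde x\ne0$, the upper sign belonging to the unstable one. We choose the signs of $a$ and $b$ so that, for $m=0$, the points $\mathbf u(0)$ and $\mathbf s(0)$ lie in $\{x>1\}$.

Normal forms at the collinear points are well known; see for instance \cite{CCP}. We include the one computation that we need.

\begin{lemma}\label{lem:twist}
$K_0^{(4)}(-2,\omega)<0$.
\end{lemma}

\begin{proof}
With $s=y^2+z^2$, the cubic and quartic terms of $-3/r$ at $L_H$ are
\[
V^{(3)}=3\tilde x^3-\tfrac92\tilde xs,\qquad V^{(4)}=-3\tilde x^4+9\tilde x^2s-\tfrac98s^2 .
\]
The bounded solutions of \eqref{eq:linear} with $F=0$ are
\[
\mathbf r_1=(\alpha_1\cos\theta_1,\,-\varkappa\alpha_1\sin\theta_1,\,\alpha_2\cos\theta_2),\qquad \dot\theta_1=\omega,\quad\dot\theta_2=2,
\]
where $\varkappa\omega=4+\sqrt7$ and $\varkappa^2=5+2\sqrt7$. Each $I_j$ is a positive multiple of $\alpha_j^2$. The second order averaging formula gives
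\[
K_0^{(4)}=\big\langle V^{(4)}(\mathbf r_1)-\tfrac12F\cdot\mathbf r_2\big\rangle .
\]
Here the average is over $\theta_1,\theta_2$, and $\mathbf r_2$ is the response of \eqref{eq:linear}, with the same harmonics, to the force $F=-\nabla V^{(3)}(\mathbf r_1)$:
\begin{align*}
F_1&=\tfrac94\big[(\varkappa^2-2)\alpha_1^2+\alpha_2^2-(\varkappa^2+2)\alpha_1^2\cos2\theta_1+\alpha_2^2\cos2\theta_2\big],\\
F_2&=-\tfrac92\varkappa\alpha_1^2\sin2\theta_1,\qquad
F_3=\tfrac92\alpha_1\alpha_2\big[\cos(\theta_1+\theta_2)+\cos(\theta_1-\theta_2)\big].
\end{align*}
Forces $(f,0,0)$, $(f\cos\Omega t,\tilde f\sin\Omega t,0)$ and $(0,0,f\cos\Omega t)$ contribute to $-\frac12\langle F\cdot\mathbf r_2\rangle$ the amounts
\[
\frac{f^2}{18},\qquad \frac{(\Omega^2-3)f^2-4\Omega f\tilde f+(\Omega^2+9)\tilde f^2}{4(\Omega^4+2\Omega^2-27)},\qquad \frac{f^2}{4(\Omega^2-4)},
\]
respectively. Also
\[
\langle V^{(4)}(\mathbf r_1)\rangle=\big(-\tfrac98+\tfrac98\varkappa^2-\tfrac{27}{64}\varkappa^4\big)\alpha_1^4+\big(\tfrac94-\tfrac9{16}\varkappa^2\big)\alpha_1^2\alpha_2^2-\tfrac{27}{64}\alpha_2^4 .
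\]
Adding these terms,
\[
K_0^{(4)}=\Big(\frac{81(905+380\sqrt7)}{64(429-48\sqrt7)}-\frac9{64}\varkappa^4\Big)\alpha_1^4+\frac98\Big(1-\frac9{16-\omega^2}\Big)\alpha_1^2\alpha_2^2-\frac9{116}\alpha_2^4 .
\]
The first coefficient is less than $8.1-14.8$, and the second is positive because $\omega^2<7$. So all three terms are negative when $I_1$ and $I_2$ are given opposite signs.
\end{proof}

Define $\varrho>0$ by $h-H(L)=m^2\varrho^2$. From now on we consider a sequence of parameters $(m_n,\varrho_n)$ with
\begin{equation}\label{eq:limit}
\varrho_n\to0,\qquad m_n/\varrho_n\to0,
\end{equation}
and usually omit the index $n$. In the variable $\hat\xi=\xi/\varrho$, the sphere $\Lambda_h$ converges smoothly to the ellipsoid
\begin{equation}\label{eq:ellipsoid}
\tfrac\omega2|\hat\xi_1|^2+|\hat\xi_2|^2=1,
\end{equation}
and $\mathcal V=|\hat\xi_2|^2+o(1)$ on it. Let $\iota_n(u)$ be the point of $\Lambda_h$ with $\hat\xi_2=u$ and with $\hat\xi_1$ real and positive. On discs which exhaust $\D$ as $n\to\infty$, the map $\iota_n$ is defined and parameterizes a section transverse to the flow in $\Lambda_h$. Let $\cG_n$ be the set of local maps $g$ such that
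\begin{equation}\label{eq:Gn}
\iota_n(u)\preceq\iota_n(g(u))\quad\text{for all $u$ in the domain of }g .
\end{equation}
It is closed under composition.

\begin{proposition}\label{prop:inner}
All the maps $R_\phi$ and $S_t$ are approximated by $(\cG_n)$.
\end{proposition}

\begin{proof}
Let $f_n$ be the return map of the section. It fixes $0$ by symmetry, and its positive and negative iterates belong to $\cG_n$. Without the remainder in \eqref{eq:bnf}, it would be the rotation by the angle $-2\pi\,\partial_{I_2}K_m/\partial_{I_1}K_m$, with $I_1$ determined by the energy. The remainder contributes $O(\varrho^3)$. Hence, in $C^1$ on compact subsets of $\D$,
\begin{equation}\label{eq:return}
f_n(u)=e^{i\vartheta_n}\big(u+i\tau\varrho^2|u|^2u+o(\varrho^2)\big),\qquad \vartheta_n\to-\frac{4\pi}\omega,\qquad \tau=-\frac{2\pi}{\omega^3}K_0^{(4)}(-2,\omega)>0 .
\end{equation}
For fixed $j$ we have $f_n^j\to R_{-4\pi j/\omega}$, and these rotations are dense in $\SO$. By a diagonal argument, for any sequence of angles $\phi_n$ there are integers $j_n$ with $f_n^{j_n}-R_{\phi_n}\to0$ in $C^1$ on compact sets. This gives the rotations.

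By \eqref{eq:return}, $R_{-j\vartheta_n}f_n^j$ is a composition of $|j|$ maps of the form $u\mapsto u\pm i\tau\varrho^2|u|^2u+o(\varrho^2)$, with uniform $C^1$ errors. This is an Euler scheme for $\dot u=i\tau|u|^2u$. For $j=\lfloor t/(\tau\varrho^2)\rfloor$ it converges to $S_t$ in $C^1$ on compact sets. The factor $R_{j\vartheta_n}$ is removed by further iterates, as above.
\end{proof}

\subsection{From conjunction to opposition}\label{sec:passage}

Along an orbit we write $\chi(t)=(w(t),e^{it}\zeta(t))$. A point $p$ \emph{escapes forward} in Hill's problem if its orbit exists for all $t\ge0$, if $\eta(t)\to-\infty$, and if $\chi(t)$ has a limit $\chi^+(p)=(w^+,\zeta^+)$ with $w^+>0$. In that case
\begin{equation}\label{eq:Kplus}
K_0=-\tfrac32(w^+)^2+\tfrac12|\zeta^+|^2 .
\end{equation}
For $m\ne0$ let $T_m^+(p)$ be the first time at which the orbit of $K_m$ reaches the opposition $\eta=-\pi/|m|$. Let $\chi_m^+(p)=(w_m^+,\zeta_m^+)$ be the value of $\chi$ at that time.

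\begin{lemma}\label{lem:passage}\
\begin{enumerate}
\item Escaping forward is an open condition on $(p,\gamma)$. The map $\chi^+$ is real analytic in $(p,\gamma)$, and it is a submersion as a function of $p$.
\item Let $\gamma=3$. On a neighbourhood of a forward escaping point, $T_m^+$ and $\chi_m^+$ are defined for small $m\neq0$, and
\[
\chi_m^+\to\chi^+,\qquad |m|T_m^+\to\frac{\pi}{3w^+}\qquad\text{in }C^1\text{ as }m\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Over a bounded time the flow depends analytically on all the data. We may therefore start at a point of the orbit where $\eta=-R$, with $R$ large, and call the initial time $t=R$. This only changes $T_m^+$ by a constant, and $\zeta^+$, $\zeta_m^+$ by a constant phase. Constants below do not depend on $R$, $m$ or the initial point. We put $T_0^+=\infty$.

While $\chi$ stays close to its initial value, \eqref{eq:decay} shows that $-\dot\eta$ lies between two positive constants. Then $|\eta|$ is comparable to $t$, and $|\dot\chi|\le Ct^{-2}$. So $\chi$ moves by at most $C/R$. For large $R$ these bounds therefore persist up to the time $T_m^+$, for all nearby initial points and parameters. This proves that escaping is an open condition and that $T_m^+$ is defined.

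For $m=0$ the same argument applies to nearby complex $(p,\gamma)$ and real $t$, with $\Re\dot\eta$ in place of $\dot\eta$. Indeed $r=-\eta\sqrt{1+O(1/\eta)}$ is holomorphic for large $|\eta|$. So $\chi^+$ is a uniform limit of holomorphic maps, and hence analytic.

Let $D$ denote the derivative with respect to the initial point at fixed time. By \eqref{eq:decay},
\[
\Big|\frac d{dt}D\chi\Big|+\Big|\frac d{dt}D\eta-E_m''(w)Dw\Big|\le Ct^{-3}\big(|D\chi|+|D\eta|\big).
\]
Apply Gronwall's inequality first to $D\eta$. This gives $|D\eta(t)|\le C(1+t\sup_{s\le t}|D\chi(s)|)$. Since $t^{-2}$ is integrable, a second application shows that $D\chi$ is bounded. Consequently
\begin{equation}\label{eq:cauchy}
|\chi(t')-\chi(t)|+|D\chi(t')-D\chi(t)|\le C/t\qquad\text{for }R\le t\le t'\le T_m^+ .
\end{equation}
Taking $m=0$ and $t=R$ shows that $\chi^+$ is a submersion.

By \eqref{eq:cauchy} and the convergence on bounded time intervals, $(\chi,D\chi)(t)$ tends uniformly to $(\chi^+,D\chi^+)$ when $m\to0$ and $t\to\infty$ with $t\le T_m^+$. Integrating the equations for $\eta$ and $D\eta$, we get $\eta/t\to-3w^+$ and $D\eta/t\to-3Dw^+$ in the same limit. Evaluating at $t=T_m^+$ gives
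\[
|m|T_m^+\to\frac\pi{3w^+},\qquad |m|\,DT_m^+=-\frac{|m|\,D\eta}{\dot\eta}\to-\frac{\pi\,Dw^+}{3(w^+)^2}.
\]
Finally, the derivative of $\chi_m^+$ is $D\chi+\dot\chi\,DT_m^+$, and the last term is $O(m^2)\,O(|m|^{-1})$.
\end{proof}

The reversor gives the corresponding statements for points which \emph{escape backward}. We denote the data by $\chi^-$, $\chi_m^-$ and $T_m^->0$, so that $\eta=\pi/|m|$ at time $-T_m^-$. Where the denominators do not vanish we put
\[
\sigma^\pm=\zeta_2^\pm/\zeta_1^\pm,\qquad \sigma_m^\pm=\zeta_{2,m}^\pm/\zeta_{1,m}^\pm .
\]
The functions $w^\pm$ and $\sigma^\pm$ are constant along orbits of Hill's problem. Under the reflection, $w^\pm$ is even and $\sigma^\pm$ is odd.

\subsection{Encounters in Hill's problem}\label{sec:encounters}

Let $\gamma=3$ and consider the planar critical level outside the equilibrium,
\[
\mathcal M=\{\zeta_2=0,\ K_0=-9/2,\ x>1\}.
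\]

\begin{lemma}\label{lem:escape}
The flow on $\mathcal M$ is complete, and $\dot\eta\le-\frac32\min(x-1,1)$ on $\mathcal M$. In each time direction, an orbit in $\mathcal M$ either tends to $L_H$ or escapes.
\end{lemma}

\begin{proof}
The speed $v$ satisfies $v^2=3x^2+6/r-9<3x^2$, and also
\begin{equation}\label{eq:speed}
v^2\le3x^2+\frac6x-9=\frac{3(x-1)^2(x+2)}x\le9(x-1)^2 .
\end{equation}
This gives completeness. We have $w=\dot y+2x>0$ and $3w^2=|\zeta|^2+9-6/r\ge3$, so $w\ge1$. By \eqref{eq:speed} we also have $w\ge3-x$. Now $-\dot\eta/3\ge w-2/x^2$. For $x\ge2$ this is at least $1/2$. For $1<x\le2$ it is at least
\[
3-x-\frac2{x^2}=\frac{(x-1)(2+2x-x^2)}{x^2}\ge\frac{x-1}2 .
\]

Suppose that $\eta$ stays bounded as $t\to\infty$. Then $\min(x-1,1)$ is integrable, and it is Lipschitz in $t$ by \eqref{eq:speed}. So $x\to1$. The energy relation forces $v\to0$ and $r\to1$, so the orbit tends to $L_H$.

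Otherwise $\eta\to-\infty$. Since $|\eta|=|y-2\dot x|\le5r$, we have $r\to\infty$, and eventually $\dot\eta\le-2$. Thus $r^{-2}$ is integrable, and $\chi$ converges by \eqref{eq:hill}, with $w^+\ge1$. The reversor gives the result for negative time.
\end{proof}

Let $W^u$ and $W^s$ be the branches of the unstable and stable manifolds of $L_H$ which lie in $\mathcal M$. They pass through $\mathbf u(0)$ and $\mathbf s(0)$, and the reversor exchanges them. Since $\eta$ decreases strictly and vanishes at $L_H$, the branch $W^u$ escapes forward and $W^s$ escapes backward. Put
\[
w_*=w^+(W^u)=w^-(W^s).
\]
By \eqref{eq:Kplus}, escaping orbits in $\mathcal M$ have $|\zeta_1^\pm|^2=3(w^\pm)^2-9$. The next lemma shows that $\zeta_1^+\ne0$ on $W^u$.

\begin{lemma}\label{lem:wstar}
$w_*>2$.
\end{lemma}

\begin{proof}
Along $W^u$ we have $w\to2$ as $t\to-\infty$, and $\dot w=-3y/r^3$. It suffices to show that $y<0$ for all $t$. This holds near $t=-\infty$, by the form of the unstable eigenvector. From \eqref{eq:hill} we get $\ddot y+(1+3r^{-3})y=\eta$. So the function
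\[
\mathcal F=\tfrac12\dot y^2+\tfrac12(1+3r^{-3})y^2-\eta y
\]
tends to $0$ as $t\to-\infty$, and as long as $y<0$ it satisfies
\[
\dot{\mathcal F}=|y|\Big(\dot\eta-\frac{9\dot r|y|}{2r^4}\Big).
\]
Before the first zero of $y$ we have $w\ge2$, and hence $-\dot\eta\ge6-6/r^2\ge12(r-1)/r^2$. Also $|\dot r|\le3(r-1)$ by \eqref{eq:speed}, and $2|y|\le1+y^2\le r^2$. The second term in the bracket is thus at most $\frac{27}4(r-1)/r^2$ in absolute value. So $\mathcal F$ decreases strictly. At a first zero of $y$ we would have $\mathcal F=\frac12\dot y^2\ge0$, which is impossible.
\end{proof}

\begin{definition}
An \emph{encounter} is an orbit in $\mathcal M$ which escapes in both directions. We represent it by any of its points. It is \emph{regular} if $w^\pm>\sqrt3$ and if $dK_0$, $dw^-$, $dw^+$ are linearly independent on it.
\end{definition}

Near a regular encounter, encounters are parameterized analytically by $(w^-,w^+)$.

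\begin{lemma}\label{lem:spiral}
There is a family $\mathcal E$ of encounters, parameterized by a punctured disc, with the following properties.
\begin{enumerate}
\item It contains all orbits in $\mathcal M$ that pass close enough to $L_H$, except $W^u$ and $W^s$. For these orbits $w^\pm\to w_*$ as the distance to $L_H$ tends to zero.
\item It contains a regular encounter with $w^-=w^+=w_*$.
\item Regular encounters are dense in $\mathcal E$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of Moser and R\"ussmann \cite{Moser58,Russ}, the planar problem has analytic canonical coordinates $(\tilde a,\tilde b,\upsilon)\in\R^2\times\C$ near $L_H$ in which $K_0+\frac92$ is an analytic function of $\tilde a\tilde b$ and $|\upsilon|^2$, with leading terms $\lambda\tilde a\tilde b+\frac\omega2|\upsilon|^2$. On the critical level, $\tilde a\tilde b=-\frac\omega{2\lambda}|\upsilon|^2(1+O(|\upsilon|^2))$.

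In $\mathcal M$ take an entry section $|\tilde b|=\tilde\delta$ across $W^s$ and an exit section $|\tilde a|=\tilde\delta$ across $W^u$. Both have the coordinate $\upsilon$. Let $\mathcal E$ consist of the orbits with small $\upsilon\ne0$ on the entry section. They leave along $W^u$ because $\mathcal M$ is invariant. Lemma \ref{lem:passage} now gives the first claim.

The passage between the sections is $\upsilon\mapsto e^{-i\psi(|\upsilon|)}\upsilon$, where $\psi$ is the product of $\log(\tilde\delta^2/|\tilde a\tilde b|)$ and an analytic function $\omega/\lambda+O(|\upsilon|^2)$. Thus $\rho\,\psi'(\rho)\to-2\omega/\lambda$ as $\rho\to0$.

The map $\chi^+$ is a submersion and $\zeta_1^+\ne0$ on $W^u$. By \eqref{eq:Kplus},
\begin{equation}\label{eq:indep}
dw^+\text{ and }dK_0\text{ are independent on }W^u,
\end{equation}
and likewise $dw^-$ and $dK_0$ on $W^s$. These differentials vanish on vertical vectors. Hence $\{w^-=w_*\}$ on the entry section and $\{w^+=w_*\}$ on the exit section are regular analytic curves through $\upsilon=0$. Write one half of each as $\arg\upsilon=\phi^\mp(|\upsilon|)$, where $\phi^\mp$ have bounded derivatives. The equation
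\[
\phi^-(\rho)-\psi(\rho)-\phi^+(\rho)\in2\pi\Z
\]
has arbitrarily small simple roots. Each gives a transverse intersection of the two curves, that is, a regular encounter with $w^\pm=w_*$.

Finally, $dw^-\wedge dw^+$ is analytic and not identically zero on the punctured disc, which is connected. This gives the third claim.
\end{proof}

\subsection{A chain of encounters which changes the vertical amplitude}\label{sec:chain}

For an encounter $p$ with $w^\pm>\sqrt3$, define the real-linear map $B(p)$ of $\C$ by
\[
d\sigma^+=B(p)\,d\sigma^-\quad\text{on vertical vectors at }p .
\]
For $m=0$ let $A^u$ and $A^s$ be the derivatives of $\sigma^+\circ\mathbf u$ and $\sigma^-\circ\mathbf s$ with respect to $\xi_2$ at $\xi=0$. The vertical variational equation $\ddot z+(1+3r^{-3})z=0$ preserves the Wronskian. The vertical parts of $D\mathbf u(0)$ and $D\mathbf s(0)$ assign to $\xi_2$ the solution of this equation which is asymptotic to the linear oscillation with data $\xi_2$. Therefore
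\begin{equation}\label{eq:det}
\det B(p)=\frac{3(w^-)^2-9}{3(w^+)^2-9},\qquad \det A^u=\det A^s=\frac1{3w_*^2-9}.
\end{equation}

\begin{definition}
A \emph{chain} is a sequence $p_1,\dots,p_N$ of regular encounters, $N\ge1$, with
\[
w^-(p_1)=w_*,\qquad w^+(p_j)=w^-(p_{j+1})\quad(1\le j<N),\qquad w^+(p_N)=w_* .
\]
Its \emph{matrix} is $(A^s)^{-1}B(p_N)\cdots B(p_1)A^u$. By \eqref{eq:det} it lies in $\SL$.
\end{definition}

\begin{proposition}\label{prop:chain}
There is a chain, with $N\le3$, whose matrix is not a rotation.
\end{proposition}

\begin{proof}
Suppose that there is none.

\emph{Step 1. An invariant complex structure.} By Lemma \ref{lem:spiral} there are an open interval $\mathcal J\ni w_*$ and an analytic family of regular encounters $p_0(w',w'')$, for $w',w''\in\mathcal J$, with $w^-=w'$ and $w^+=w''$. Put
\[
M_1(w)=B(p_0(w_*,w))A^u,\qquad M_2(w)=(A^s)^{-1}B(p_0(w,w_*)).
\]
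Then $M_2(w)M_1(w)$ is the matrix of a chain of length two. If $p$ is regular and $w^\pm(p)\in\mathcal J$, then $M_2(w^+)B(p)M_1(w^-)$ is the matrix of a chain of length three. Both are rotations, so $M_1(w^+)^{-1}B(p)M_1(w^-)$ is a rotation and commutes with $J_0$. The analytic family $J(w)=M_1(w)J_0M_1(w)^{-1}$ thus satisfies $J^2=-\mathrm{Id}$ and
\begin{equation}\label{eq:invariant}
B(p)\,J(w^-(p))=J(w^+(p))\,B(p).
\end{equation}
By density, \eqref{eq:invariant} holds for all $p\in\mathcal E$ with $w^\pm(p)\in\mathcal J$.

\emph{Step 2. An identity which does not involve $J$.} For $s>1$ let $p(s,\theta)\in\mathcal M$ be the point
\[
(x,y)=(s,0),\qquad(\dot x,\dot y)=\sqrt{3s^2+6/s-9}\;(\sin\theta,\cos\theta).
\]
At $p(s,0)$ we have $\eta=0$, so its orbit cannot tend to $L_H$ in either direction. By Lemmas \ref{lem:escape} and \ref{lem:passage}, $p(s,\theta)$ is an encounter on a neighbourhood of the whole ray $\{s>1,\ \theta=0\}$, and its asymptotic data are analytic there.

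The reversor sends $p(s,\theta)$ to $p(s,-\theta)$. So at $\theta=0$ we have $w^+=w^-=:W(s)$ and $\partial_\theta w^-=-\partial_\theta w^+$. In the rest of this step everything is evaluated at $\theta=0$. Let
\[
Z=B-\tfrac12(\tr B)\,\mathrm{Id}.
\]
As $s\to1$ we have $p(s,0)\to L_H$, so \eqref{eq:invariant} applies for $s$ close to $1$. It shows that $B$ commutes with $J=J(W(s))$, so that $Z=f(s)J$ for a scalar analytic function $f$. The derivative $J'=dJ/dw$ anticommutes with $J$. Differentiating \eqref{eq:invariant} in $\theta$ therefore gives
\[
[\partial_\theta B,J]=\partial_\theta w^+\,(J'B+BJ')=\partial_\theta w^+\,(\tr B)\,J' .
\]
Since $[Z,\partial_sZ]=f^2W'[J,J']$, we obtain
\begin{equation}\label{eq:identity}
W'\,\big[Z,[\partial_\theta B,Z]\big]=\partial_\theta w^+\,(\tr B)\,[Z,\partial_sZ].
\end{equation}
The only denominator in the definition of $B$ is $\zeta_1^+$. After multiplication by a power of $|\zeta_1^+|^2$, both sides of \eqref{eq:identity} are thus analytic on $(1,\infty)$. Hence \eqref{eq:identity} holds for every $s>1$ with $\zeta_1^+\ne0$.

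\emph{Step 3. Distant encounters.} Divide $w,\eta,\zeta$ by $s$. This leaves $B$ unchanged and replaces $\gamma=3$ by $\gamma=3s^{-3}$. The new initial position is $(1,0)$, and the new speed is $(3-9s^{-2}+6s^{-3})^{1/2}$. As $s\to\infty$ we obtain a solution of \eqref{eq:hill} with $\gamma=0$, $K_0=0$ and $w=2+\sqrt3\cos\theta$. Put $e_0=\sqrt3/2$. After a shift of time, this solution is $2w$ times
\begin{equation}\label{eq:free}
x=1-e_0\cos t,\qquad y=\eta_0-\tfrac32t+2e_0\sin t,\qquad \zeta_1=-e_0e^{-it}.
\end{equation}
Here $\eta_0=\frac32t_0-\sqrt3\sin t_0$, where $t_0$ is the small solution of $w\sin t_0=\sin\theta$. In particular $\eta_0=0$ and $d\eta_0/d\theta\ne0$ at $\theta=0$.

This solution avoids $r=0$ and escapes in both directions. By Lemma \ref{lem:passage}, the scaled asymptotic data are analytic in $(1/s,\theta)$ near $(0,0)$, with $\zeta_1^\pm\ne0$. For $\gamma=0$ we have $w^+=w^-$ and $B=\mathrm{Id}$, whatever the initial point. It follows that
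\[
B=\mathrm{Id}+3s^{-3}A(1/s,\theta)
\]
with $A$ analytic, and that at $\theta=0$
\[
W'\to2+\sqrt3,\qquad \partial_\theta w^+=\tfrac12\partial_\theta(w^+-w^-)=O(s^{-2}),\qquad [Z,\partial_sZ]=O(s^{-8}).
\]
For the last estimate write $Z=s^{-3}\tilde Z(1/s)$, so that $[Z,\partial_sZ]=-s^{-8}[\tilde Z,\tilde Z']$. The right side of \eqref{eq:identity} is thus $O(s^{-10})$. The coefficient of $s^{-9}$ on the left side must vanish:
\begin{equation}\label{eq:bracket}
\big[A_0,[A_1,A_0]\big]=0,\qquad A_0=A(0,0),\quad A_1=\partial_\theta A(0,0).
\end{equation}

\emph{Step 4. Contradiction.} By \eqref{eq:hill}, a vertical variation $\sigma=\zeta_2/\zeta_1$ along a planar orbit satisfies
\[
\dot\sigma=-\frac\gamma{r^3}\Big[\Big(\frac i2+\frac{2y-ix}{\zeta_1}\Big)\sigma+\frac{i\bar\zeta_1}{2\zeta_1}\,\bar\sigma\Big].
\]
For the scaled orbits the coefficients are $O(\gamma/(1+t^2))$, uniformly for large $s$. Taking the first order in $\gamma$, we find $A(0,\theta)\sigma=(2w)^{-3}(\alpha\sigma+\beta\bar\sigma)$, where
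\[
\alpha(\eta_0)=-\int_\R\Big(\frac i2-\frac{(2y-ix)e^{it}}{e_0}\Big)\frac{dt}{r^3},\qquad \beta(\eta_0)=-\frac i2\int_\R\frac{e^{2it}}{r^3}\,dt
\]
are computed along \eqref{eq:free}. The substitution $t\mapsto-t$ gives $\alpha(-\eta_0)=-\overline{\alpha(\eta_0)}$, and the same for $\beta$. So $\alpha(0)$ and $\beta(0)$ are imaginary, while $\alpha'(0)$ and $\beta'(0)$ are real. For $\eta_0=0$ put
\begin{equation}\label{eq:integrals}
\mathcal I_1=\int_0^\infty\frac{x\cos t-2y\sin t}{r^3}\,dt,\qquad \mathcal I_2=\int_0^\infty\frac{y\sin2t}{r^5}\,dt .
\end{equation}
Then
\[
\alpha(0)=-i\Big(\int_0^\infty\frac{dt}{r^3}+\frac{2\mathcal I_1}{e_0}\Big),\qquad \beta(0)=-i\int_0^\infty\frac{\cos2t}{r^3}\,dt,\qquad \beta'(0)=-3\mathcal I_2 .
\]
By Lemma \ref{lem:integrals} in the Appendix, $\mathcal I_1>0$ and $\mathcal I_2>0$.

The first inequality gives $|\alpha(0)|>|\beta(0)|$, so $A_0$ is invertible. Let $\mathsf C$ be complex conjugation. It anticommutes with $A_0$. Since $w$ is even in $\theta$, the second inequality gives $A_1=c_1\mathrm{Id}+c_2\mathsf C$ with $c_1,c_2$ real and $c_2\ne0$. Hence
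\[
\big[A_0,[A_1,A_0]\big]=-4c_2A_0^2\,\mathsf C\ne0,
\]
which contradicts \eqref{eq:bracket}.
\end{proof}

\subsection{The scattering map of a chain}\label{sec:scattering}

We now turn a chain into a family of homoclinic orbits to $\Lambda_h$ which go $N+1$ times around the Sun. During each turn $w$ and $\sigma$ hardly change, while $\zeta$ rotates through an angle close to $2\pi/(3|m|w)$. A change of order $m$ in $w$ is therefore enough to match the phases. This is where the condition $|m|\ll\varrho$ enters.

\begin{proposition}\label{prop:scattering}
Let $p_1,\dots,p_N$ be a chain whose matrix $B_*$ has singular values $\kappa>1$ and $\kappa^{-1}$. Under \eqref{eq:limit}, the map $\Delta=\diag(\kappa,\kappa^{-1})$ is approximated by $(\cG_n)$. This remains true when the flow is restricted to
\[
\mathcal N=\{|w|+|\zeta|<C_0,\ |Q-Q_*|>|m|/2\},
\]
where $C_0$ depends only on the chain.
\end{proposition}

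\begin{proof}
\emph{Step 1. The equations.} Represent each $p_j$ by its point on the hyperplane $\{\eta=0\}$, which it crosses transversally by Lemma \ref{lem:escape}. Let $p_0=\mathbf u(0)$ and $p_{N+1}=\mathbf s(0)$, taken at $m=0$. For $0\le j\le N$ put $w_j=w^+(p_j)=w^-(p_{j+1})$. The unknowns are $\xi,\xi'\in\C^2$ near zero and points $q_j\in\{\eta=0\}$ near $p_j$, for $1\le j\le N$. Put $q_0=\mathbf u(\xi)$ and $q_{N+1}=\mathbf s(\xi')$. With fixed local branches of the arguments, let
\[
\Theta_m(q_j,q_{j+1})=|m|\big(T_m^+(q_j)+T_m^-(q_{j+1})-\arg\zeta_{1,m}^+(q_j)+\arg\zeta_{1,m}^-(q_{j+1})\big).
\]
By Lemma \ref{lem:passage},
\begin{equation}\label{eq:Theta}
\Theta_m(q_j,q_{j+1})\to\frac\pi{3w^+(q_j)}+\frac\pi{3w^-(q_{j+1})}\qquad\text{in }C^1 .
\end{equation}
For integers $k_j$, to be chosen, consider the system
\begin{gather}
K_m(q_j)=K_m(L)+\varrho^2\qquad(0\le j\le N+1),\label{eq:sys1}\\
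w_m^+(q_j)=w_m^-(q_{j+1}),\quad \sigma_m^+(q_j)=\sigma_m^-(q_{j+1}),\quad \Theta_m(q_j,q_{j+1})=2\pi|m|k_j\qquad(0\le j\le N).\label{eq:sys2}
\end{gather}
For a solution, the forward orbit of $q_j$ and the backward orbit of $q_{j+1}$ reach the opposition with the same $w$, $\zeta_2/\zeta_1$, $\arg\zeta_1$ and energy. Both values of $|\zeta_1|$ are close to $(3w_j^2-9)^{1/2}>0$. When the other three quantities are fixed, $K_m$ is strictly increasing in $|\zeta_1|$ there, by \eqref{eq:Km} and \eqref{eq:decay}. So the two points coincide. A solution is thus an orbit from $\mathbf u(\xi)$ to $\mathbf s(\xi')$, with $\xi,\xi'\in\Lambda_h$. By the proof of Lemma \ref{lem:passage}, it stays in $\mathcal N$ for a suitable $C_0$.

\emph{Step 2. An approximate solution.} Let $q_0^m=\mathbf u(0)$ and $q_{N+1}^m=\mathbf s(0)$, taken at the given $m$. The encounters are regular, and $(K_m,w_m^-,w_m^+)$ converges in $C^1$ near each of them. By the inverse function theorem there are planar points $q_j^m\to p_j$ in $\{\eta=0\}$, for $1\le j\le N$, with $K_m(q_j^m)=K_m(L)$ and
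\[
w_m^+(q_j^m)=w_m^-(q_{j+1}^m)\qquad(0\le j\le N),
\]
where for $0<j<N$ we prescribe the common value $w_j$. The equations for $\sigma$ hold because all these points are planar. Choose $k_j$ so that
\[
|\Theta_m(q_j^m,q_{j+1}^m)-2\pi|m|k_j|\le\pi|m| .
\]

\emph{Step 3. Rescaling.} Put $\xi=\varrho\hat\xi$, $\xi'=\varrho\hat\xi'$ and $q_j=q_j^m+\varrho\hat q_j$. Write each equation with zero on the right. Divide the first and last equations in \eqref{eq:sys1} by $\varrho^2$. By \eqref{eq:bnf} they converge to the equation \eqref{eq:ellipsoid} for $\hat\xi$ and for $\hat\xi'$.

Divide all the other equations by $\varrho$. Their errors at the approximate solution are $O(\varrho^2+|m|)$, which is $o(\varrho)$ by \eqref{eq:limit}. So they converge, in $C^1$ on compact sets, to the homogeneous linearized equations at $m=0$. By \eqref{eq:Theta} these are $dK_0\,\hat q_j=0$ for $1\le j\le N$, and
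\[
dw^+\hat q_j=dw^-\hat q_{j+1},\qquad dw^+\hat q_j+dw^-\hat q_{j+1}=0,\qquad d\sigma^+\hat q_j=d\sigma^-\hat q_{j+1}
\]
for $0\le j\le N$. Here $\hat q_0=D\mathbf u(0)\hat\xi$ and $\hat q_{N+1}=D\mathbf s(0)\hat\xi'$.

By the reflection symmetry this linear system splits into a planar and a vertical part. The vertical part determines all vertical components from $u:=\hat\xi_2$, and gives $\hat\xi_2'=B_*u$. The planar part gives $dw^+\hat q_j=dw^-\hat q_{j+1}=0$. By regularity, the planar components of $\hat q_1,\dots,\hat q_N$ then vanish.

There remain one real linear equation for $\hat\xi_1$ and one for $\hat\xi_1'$. Neither is trivial. Indeed, the image of the $\xi_1$-plane under $D\mathbf u(0)$, together with the flow direction, spans the planar part of $\ker dK_0$. By \eqref{eq:indep}, $dw^+$ does not vanish identically on it. The same applies to $D\mathbf s(0)$ and $dw^-$. So for suitable constant angles $\phi,\phi'$ the limit system has the solution
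\begin{equation}\label{eq:solution}
\hat\xi=\Big(e^{i\phi}\sqrt{\tfrac2\omega(1-|u|^2)},\ u\Big),\qquad \hat\xi'=\Big(e^{i\phi'}\sqrt{\tfrac2\omega(1-|B_*u|^2)},\ B_*u\Big).
\end{equation}
With $u$ as a parameter, there are $5N+6$ equations and $5N+6$ unknowns. The discussion above shows that the Jacobian at \eqref{eq:solution} is invertible for all $u\in\D\cap B_*^{-1}\D$.

By the implicit function theorem, over any compact subset of this domain and for large $n$, the system \eqref{eq:sys1}--\eqref{eq:sys2} has a locally unique solution. Its components $\hat\xi_n(u)$ and $\hat\xi_n'(u)$ converge to \eqref{eq:solution} in $C^1$. By uniqueness and symmetry, the solution is planar for $u=0$.

\emph{Step 4. Transversality.} Let $\Phi_T(\mathbf u(\xi))=\mathbf s(\xi')$ be one of these orbits, and suppose that $\partial_a(a\circ\Phi_T)=0$ at $\mathbf u(\xi)$. The vector field at $\mathbf u(\xi)$ is $\lambda_u\delta\,\partial_a+D\mathbf u\,X(\xi)$, and the derivative of $a\circ\Phi_T$ along it vanishes. Hence $D\Phi_T$ maps $D\mathbf u\,X(\xi)$ into $\ker da$. This space is spanned by the flow direction and the image of $D\mathbf s$.

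Project this solution of the variational equation along the flow onto the successive sections. We obtain a solution of the linearization of \eqref{eq:sys1}--\eqref{eq:sys2} whose $\xi$-component is $X(\xi)$. Since the Jacobian is invertible, $X(\xi)$ must be tangent to the surface $u\mapsto\varrho\hat\xi_n(u)$. This is false for large $n$, because $\arg\hat\xi_1$ is constant on the limit surface \eqref{eq:solution} and changes at the rate $-\omega$ along the limit flow. So the connections are transverse.

\emph{Step 5. Conclusion.} Move the two end points along the flow in $\Lambda_h$ to the section $\iota_n$. This takes a bounded time. The resulting coordinates converge in $C^1$ to $R'u$ and $R''B_*u$, for some rotations $R'$ and $R''$, and they vanish for $u=0$. So the restriction of $R''B_*R'^{-1}$ to the points of $\D$ with image in $\D$ is approximated by $(\cG_n)$. The singular value decomposition and Proposition \ref{prop:inner} give the same for $\Delta$.
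\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix a chain given by Proposition \ref{prop:chain}, and restrict the flow to the corresponding set $\mathcal N$. Orbits in $\mathcal N$ satisfy the two distance bounds in the theorem.

Suppose that for some $\varepsilon$ no constant $c$ works. Since $\mu=3|m|^3$ and $h-H(L)=m^2\varrho^2$, there is then a sequence of parameters satisfying \eqref{eq:limit} for which the conclusion fails at every $n$. By Propositions \ref{prop:inner} and \ref{prop:scattering}, the sets $\cG_n$ defined in \eqref{eq:Gn} approximate all the model maps.

Fix $r<1$ with $r^2>1-\varepsilon$, and let $\mathcal U_n\subset\Lambda_h$ be the union of the orbits through $\iota_n(\D_r)$. This set is open. For large $n$ it contains $\Lambda_h^\varepsilon$, because a point of $\Lambda_h^\varepsilon$ reaches the section in bounded time, with $|\hat\xi_2|^2\le1-\varepsilon+o(1)$.

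The orbits through a non-empty open subset of $\mathcal U_n$ meet $\iota_n(\D_r)$ in a non-empty open set. So by Theorem \ref{th:maps}, for large $n$ the set $\mathcal U_n$ satisfies the hypothesis of Theorem \ref{th:flows}. All itineraries in $\mathcal U_n$ are therefore realized by orbits in $\mathcal N$, which is a contradiction.
\end{proof}

\section{Closing remarks, future work}\label{sec:closing}

We have proved diffusion along the center manifolds of $L_1$ and $L_2$ without computing the unstable orbit of Hill's problem. The quantitative input consists of the differential inequalities of Section \ref{sec:encounters}, three normal form coefficients and the signs of two integrals. The price is that the argument does not say which chain works or how large $\kappa$ is. Validated computations like those of \cite{CR} could supply this information. Together with explicit versions of Lemma \ref{lem:passage}, they might lead to an explicit range of masses.

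Three further questions remain open. The first is whether a single orbit can accumulate on all of $\Lambda_h$. Our method fails at the vertical Lyapunov orbit, where the solution \eqref{eq:solution} degenerates. The second concerns energies with $h-H(L)\ll\mu^{4/3}$, where the phases can no longer be adjusted and the behaviour may depend sensitively on $\mu$. The third is the speed of the drift, on which our use of recurrence gives no information.

\section{Appendix}

Here we determine the signs of the integrals \eqref{eq:integrals}. In them
\[
x=1-\tfrac{\sqrt3}2\cos t,\qquad y=\sqrt3\sin t-\tfrac32t,\qquad r^2=x^2+y^2 .
\]
Both integrals are dominated by the close approach at $t=0$, so rough bounds suffice.

\begin{lemma}\label{lem:integrals}
$\mathcal I_1>0$ and $\mathcal I_2>0$.
\end{lemma}

\begin{proof}
Taylor's formula gives
\begin{equation}\label{eq:taylor}
0.232\,t-0.289\,t^3\le y\le0.233\,t-0.274\,t^3\qquad(0\le t\le1).
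\end{equation}
Hence $y\ge0$ on $[0,0.89]$. Also $y<0$ on $[1,\pi/2]$, because $y(1)<0$ and $y$ decreases there. On $[0,0.2]$ we have $x\le0.152$ and $0\le y\le0.047$. So $r\le0.16$ there, which gives $r^{-3}\ge244$ and $r^{-5}\ge9500$.

On $[\pi/2,\pi]$ we have $r\ge x\ge1$. For $t\ge\pi$ we have $r\ge\frac32t-\sqrt3\ge2.98$. Therefore
\begin{equation}\label{eq:tail}
\int_{\pi/2}^\infty\frac{dt}{r^2}\le\frac\pi2+\frac1{1.5\cdot2.98}<1.8 .
\end{equation}

Consider $\mathcal I_1$. On $[0,1]$ we have $x\cos t\ge0.133$, since this is a concave function of $\cos t$ and the bound holds at both ends. By \eqref{eq:taylor}, $2y\sin t\le0.1$ on $[0,1]$, and $2y\sin t\le0.02$ on $[0,0.2]$. So the numerator $x\cos t-2y\sin t$ is non-negative on $[0,\pi/2]$ and at least $0.11$ on $[0,0.2]$. Its absolute value never exceeds $2r$. By \eqref{eq:tail},
\[
\mathcal I_1\ge0.2\cdot0.11\cdot244-3.6>1 .
\]

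Consider $\mathcal I_2$. The integrand is non-negative on $[0,0.89]$. On $[0,0.2]$ we have $y\ge0.22\,t$ and $\sin2t\ge1.9\,t$, so this interval contributes at least
\[
0.22\cdot1.9\cdot9500\cdot\frac{0.2^3}3>10.5 .
\]
For all $y$ we have $|y|r^{-5}\le0.287\,x^{-4}$, the maximum over $y$ being attained at $|y|=x/2$. On $[0.89,\pi/2]$ we have $x\ge0.45$, so this interval contributes at most $4.8$ in absolute value. For $t\ge\pi/2$ the integrand is bounded by $r^{-4}\le r^{-2}$. Hence $\mathcal I_2\ge10.5-4.8-1.8>0$.
\end{proof}

\end{document}
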